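\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[Convex equations and higher Sobolev regularity]
{Convex fully nonlinear elliptic equations with Hessians of unbounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that solutions of uniformly elliptic Bellman equations with constant coefficients need not belong to $W^3_1$. In a fixed large dimension, their pointwise third derivatives can fail to be summable to any prescribed positive power. For every $\alpha>0$ there is a dimension in which the Hessian can lie outside $W^\alpha_1$ and fail to be $C^\alpha$ on a set of almost full dimension.
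\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that solutions of convex fully nonlinear elliptic equations need not have three derivatives in the sense of Sobolev, nor $2+\alpha$ derivatives for any $\alpha>0$ fixed in advance. The examples are Bellman equations with constant coefficients and zero right-hand side. They limit how far the $L_p$-theory of such equations, with or without weights, can follow the linear theory.

A linear elliptic equation with constant coefficients gains two derivatives in Sobolev spaces of every order. For convex nonlinear equations the basic fact is the theorem of Evans \cite{Ev} and Krylov \cite{Kr82}: the Hessian of a solution is H\"older continuous with a small exponent. It underlies Caffarelli's $W^2_p$ estimates \cite{Ca}, their extension to VMO coefficients \cite{Kr10}, and the weighted and mixed-norm estimates of Dong and Krylov \cite{DK}. These Sobolev estimates all stop at second derivatives. For the maximum of \emph{two} linear operators, Brezis and Evans \cite{BE} went one step further and proved that solutions are in $W^3_2$. As far as we know, it was open whether this, or even $W^3_1$ regularity, holds for general convex equations.

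Denote by $\bS$ the space of symmetric $d\times d$ matrices, and by $\bS_\delta$, $\delta\in(0,1)$, the set of those with spectrum in $[\delta,\delta^{-1}]$. By a \emph{Bellman operator} we mean
\begin{equation}\label{bellman}
F[u]=F(D^2u)=\max_{a\in\cA}a^{ij}D_{ij}u,
\end{equation}
where $\cA$ is a compact subset of some $\bS_\delta$. Thus $F$ is convex, positively homogeneous, and uniformly elliptic. For $\alpha\in(0,1)$, $W^\alpha_1(B)$ is the space of $f\in L_1(B)$ such that $|f(x)-f(x')|\,|x-x'|^{-d-\alpha}$ is summable over $B\times B$. When $B$ is a ball, this space contains all functions of bounded variation.

Our main result is Theorem \ref{main}. Let $K\ge4$ be an integer, $2/(K-1)<\alpha<1$, $\varepsilon>0$, and $d\ge K(3600K^2+2)$. We construct a Bellman operator and a solution $u\in C^2(\bar B_1)$ of $F[u]=0$, smooth outside a closed null set $\Sigma$, such that
$$
D^2u\notin W^\alpha_1(B_{1/2}),\qquad \int_{B_{1/2}\setminus\Sigma}|D^3u|^\varepsilon\,dx=\infty .
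$$
The set $\Sigma$ has Hausdorff dimension at least $d-\varepsilon$, and $D^2u$ is not $C^\alpha$ at any of its points. Taking $K=4$, we see that in a fixed dimension convexity gives no summability of third derivatives that is independent of $\delta$. Letting $K\to\infty$, we see that no Sobolev space of order greater than two contains all solutions in all dimensions. Corollaries \ref{cor1} and \ref{cor2} give the consequences for weighted and mixed-norm spaces and for a priori estimates. Our dimensions are very large and our sets $\cA$ are not finite. Low dimensions, and finite families of three or more operators, remain open.

The proof rests on the following count. We split the variables into $K$ blocks and build $u$ on a tree of boxes. At each generation one block is left alone, the other blocks are refined by a large factor $R$, and the size of $u$ drops by about $R^{-2}$. This is compatible with convexity, because the operator that is active there diffuses almost only in the block left alone. If the blocks take turns, then after $K$ generations lengths have dropped by $R^{-(K-1)}$ and $u$ by about $R^{-2K}$. Hence the Hessian has dropped only by about $R^{-2}$, while the fraction of volume retained does not depend on $R$. The difficulty is that $F$ may not depend on $x$. We deal with it by adding to $u$ terms whose Hessians record the position inside the current box, so that small errors can be absorbed into $F$ without losing convexity. These terms are exponentially small in the middle of the box, where they are removed to make room for later generations.

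Several positive results on third derivatives are known. Solutions are in $W^3_2$ when $d=2$, by the linear estimate of \cite{Ta}. They are in $C^{2,1}$ for two operators in the plane \cite{CDS}. For any uniformly elliptic $F$, Armstrong, Silvestre, and Smart \cite{ASS} deduced from the $W^2_\varepsilon$ estimate of Lin \cite{Lin} that third derivatives exist almost everywhere and are summable to a power depending on $d$ and $\delta$. Our theorem shows that this power can be arbitrarily small even for convex $F$. The closest negative result is that of Fern\'andez-Real \cite{FR}. He constructed homogeneous solutions of Bellman equations with non-Lipschitz Hessians, including solutions in $\bR^4$ of any degree between $2$ and $3$. This rules out $W^3_p$ regularity for large $p$, but these solutions do belong to $W^3_2$.

Some ingredients of our construction have predecessors. Building the operator from a given function is the method of Nadirashvili and Vl\u adu\c t \cite{NV}, who used it for nonconvex equations. Passing from one exponential mode to the next by cut-offs goes back to Pli\'s \cite{Pl} and Miller \cite{Mi}. Multiscale counterexamples for \emph{linear} equations with measurable coefficients are given in \cite{Na} and \cite{LST}; the latter produces solutions of unbounded variation. None of these results is used below.

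Section \ref{s2} contains a lemma on convex functions with prescribed values. In Section \ref{s3} we construct the terms that record position, and in Section \ref{s4} we assemble them into the function $u$. In Section \ref{s5} we define $F$ and prove the main result and its corollaries.

\section{Convex functions with prescribed values}\label{s2}

Let $Y$ be a finite product of compact intervals and circles, with its flat metric. Throughout the paper $\|\cdot\|_2$ is the $C^2$-norm on such a product.

\begin{definition}\label{def}
Smooth functions $A:Y\to\bR^n$ and $v:Y\to\bR$ are \emph{in convex position} if the following holds.

(i) At each point, the vector $A$ and its first-order partial derivatives are linearly independent.

(ii) There is $c>0$ such that for each $\xi_0\in Y$ one can find a unit vector $l$ for which $f=v-l\cdot A$ satisfies
$$
f(\xi_0)=0,\quad Df(\xi_0)=0,\quad f(\xi)\ge c\dist^2(\xi,\xi_0)\quad\text{for all }\xi\in Y.
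$$
\end{definition}

\begin{lemma}\label{ext}
Let $A,v$ be in convex position. There is $\delta_0>0$ with the following property. If $\|A'-A\|_2+\|v'-v\|_2\le\delta_0$, then there is a function $H$ on $\bR^n$, a supremum of linear forms of norm at most $2$, such that $H(A'(\xi))=v'(\xi)$ for all $\xi\in Y$.
\end{lemma}

\begin{proof}
Fix $\xi_0$ and take $l$, $f$ from (ii). The constants $N$ below do not depend on $\xi_0$, $A'$, or $v'$. By (i) and compactness, for small $\delta_0$ the map
$$
l'\mapsto\big(l'\cdot A'(\xi_0),\,l'\cdot DA'(\xi_0)\big)
$$
has a right inverse of norm at most $N$. Since $\|v'-l\cdot A'-f\|_2\le N\delta_0$, there is $l'$ with $|l'-l|\le N\delta_0$ such that $f'=v'-l'\cdot A'$ vanishes at $\xi_0$ together with its gradient. Then $\|f'-f\|_2\le N\delta_0$, and Taylor's formula along a shortest segment gives $|f'-f|\le N\delta_0\dist^2(\cdot,\xi_0)$. For small $\delta_0$ we get $|l'|\le2$ and $f'\ge0$. In other words, $l'\cdot A'\le v'$ on $Y$, with equality at $\xi_0$. Take for $H$ the supremum of these forms $l'$ over all $\xi_0$.
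\end{proof}

\section{Building blocks}\label{s3}

Fix an integer $K\ge4$ and set
$$
q=300K^2,\quad m=12q,\quad d=K(m+2).
$$
We split $x\in\bR^d$ into $K$ \emph{blocks} $x^j=(t_j,y_j,w^j)\in\bR\times\bR\times\bR^m$. The index $j$ is taken modulo $K$, and $z_j=t_j+iy_j$. For a large integer $\lambda$ put
$$
\nu=\lambda^{-6},\qquad L_j=\partial_{t_j}^2+\partial_{y_j}^2+\nu\Delta_{w^j}.
$$

To each of the $K(m+1)$ coordinates $s$ other than the $t_j$ we attach two angles, $s$ and $\sqrt2\,s$ modulo $2\pi$. Together they form a point $\theta(x)$ of a torus. The \emph{state space} is
$$
X=[-1,1]^K\times[0,1]\times\bT^{2K(m+1)},\qquad \xi=(t,p,\theta).
$$
We call $p$ the \emph{label}. For each fixed $p$, a function $f$ on $X$ defines the function $f(t,p,\theta(x))$ of $x$, and we use the same letter for both. Differentiation in $x$ corresponds to operators with constant coefficients on $X$. Note that $\|f\|_2$ involves derivatives in all the variables of $X$.

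Let $\zeta$ run through the following functions on $X$:
$$
e^{z_j},\quad e^{\sqrt2z_j},\quad e^{is},\quad e^{i\sqrt2s},\quad e^{ip},
$$
where $j$ is arbitrary and $s$ is any component of any $w^j$. Together they give a smooth embedding of $X$. Let $g:X\to\mathbb C^J$, where $J=6K(m+1)+4$, have first component $1$ and remaining components $1+\varrho\zeta$ with $\varrho^3=1$. We have
\begin{equation}\label{cube}
\sum_\varrho|1+\varrho\zeta|^2=3+3|\zeta|^2,\qquad \sum_\varrho\bar\varrho\,|1+\varrho\zeta|^2=3\zeta .
\end{equation}
In particular $v:=|g|\ge1$ depends only on $t$. On $Y=X\times\bT$ define
$$
Z(\xi,\omega)=e^{i\omega}g(\xi)\in\mathbb C^J=\bR^{2J}.
$$
Each of the real components $Z_\beta$, $1\le\beta\le2J$, involves at most one $w$-coordinate.

We want to make the $Z_\beta$ appear as entries of a Hessian. In each block $j$, split the components of $w^j$ into four sets $S_1,S_1',S_2,S_2'$ of $3q$ elements. An \emph{edge} is a pair $e=(s,s')$ in $S_1\times S_1'$ or in $S_2\times S_2'$, and we write $D_e=\partial_s\partial_{s'}$. Cut each of these two products into $q^2$ disjoint $3\times3$ \emph{grids}.

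To every triple $(k,\pm,\beta)$, with $k$ taken modulo $K$, assign its own grid in block $j$. We take it in $S_2\times S_2'$ if $Z_\beta$ involves a coordinate from $S_1\cup S_1'$, and in $S_1\times S_1'$ otherwise. This is possible because $4KJ\le q^2$. For an edge $e$ of this grid put $\beta(e)=\beta$. Let $\cE_j^{k\pm}$ be the set of edges of block $j$ assigned to $(k,\pm)$, and let $\cE_j^k=\cE_j^{k+}\cup\cE_j^{k-}$. Our choice ensures that
\begin{equation}\label{sep}
\begin{gathered}
\text{the $w$-coordinate involved in $Z_{\beta(e)}$, if any, is not an end of $e$}\\
\text{and does not form an edge with an end of $e$.}
\end{gathered}
\end{equation}

Fix a smooth $2\pi$-periodic function $\phi$ such that $|\phi'|\le1$, with $|\phi'|=1$ at distance at least $\pi/8$ from $\pi\bZ$. For the edge $e=(s_n,s'_l)$ of a grid $\{s_0,s_1,s_2\}\times\{s_0',s_1',s_2'\}$ set
$$
\Phi_e=\phi(s_n-l\pi/3)\,\phi(s'_l-n\pi/3),\qquad \Psi_e=D_e\Phi_e .
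$$
Finally, define functions on $Y$ by
$$
A_j^{k\pm}=\big(\Psi_eZ_{\beta(e)}\big)_{e\in\cE_j^{k\pm}}.
$$

\begin{lemma}\label{position}
Each $A=A_j^{k\pm}$ is in convex position with $v$, and $|A|\ge1$.
\end{lemma}

\begin{proof}
Fix $(\xi_0,\omega_0)\in Y$. Call an edge \emph{good} if, at $\xi_0$, both arguments of $\phi$ in $\Phi_e$ are at distance at least $\pi/6$ from $\pi\bZ$. Each of the six coordinates of a grid spoils at most one of its nine edges. Hence for every $\beta$ there is a good edge $e(\beta)$. When $\dist(\xi,\xi_0)\le\pi/24$, the function $\Psi_{e(\beta)}$ is constant and equals $1$ or $-1$. On this set, therefore, all components of $Z$ occur up to sign among those of $A$. In particular $|A|\ge|Z|\ge1$.

Suppose $c_0A+\partial A=0$ at $(\xi_0,\omega_0)$, where $\partial$ is a derivative along a vector. Then $c_0Z+\partial Z=0$. The first complex component of $Z$ is $e^{i\omega}$, so $c_0=0$ and the vector has no $\omega$-component. Then $\partial\zeta=0$ for all $\zeta$, and the vector is zero. This proves (i) of Definition \ref{def}.

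To prove (ii), put $\hat Z=Z/v$. This is a smooth embedding of $Y$ into the unit sphere. Define the unit vector $l$ by
$$
l\cdot A=\sum_\beta\hat Z_\beta(\xi_0,\omega_0)\,\Psi_{e(\beta)}(\xi_0)\,A_{e(\beta)} .
$$
If $\dist(\xi,\xi_0)\le\pi/24$, then
$$
v-l\cdot A=\tfrac12\,v\,|\hat Z(\xi,\omega)-\hat Z(\xi_0,\omega_0)|^2,
$$
which has the required properties.

For the other $\xi$, let $\hat g$ be the unit vector formed by the moduli of the complex components of $g/v$. Since $|\Psi_e|\le1$, Cauchy's inequality in each complex component gives $l\cdot A\le v\,\hat g(\xi)\cdot\hat g(\xi_0)$. By \eqref{cube}, $\hat g$ is one-to-one on $X$. By compactness, $v-l\cdot A$ is then bounded below on this set by a positive constant independent of $(\xi_0,\omega_0)$.
\end{proof}

The next lemma provides functions that solve $K$ degenerate convex equations at once, with arbitrary small right-hand sides. For an integer $\mu$ set
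$$
\rho^k(t)=2e^{-\lambda}\cosh(\lambda t_k)\exp\Big(\mu\sum_{j\ne k}t_j\Big).
$$

\begin{lemma}\label{block}
There are $\mu$, $\lambda_0$, and $N$, depending only on $K$, such that for each integer $\lambda\ge\lambda_0$ and each $k$ there is a smooth function $W^k$ on $X$, defined for all real $p$, with the following properties.

{\rm(a)} All derivatives of $W^k$ on $X$ of order $n\le3$ are bounded by $N\lambda^n\rho^k$, for all real $p$.

{\rm(b)} $D_eW^k=0$ unless $e\in\bigcup_j\cE_j^k$. The vector $(D_eW^k)_{e\in\cE_k^{k+}}$ and its derivative in $t_k$ vanish nowhere on $X$.

{\rm(c)} $L_jW^k\le-\frac12\lambda^{-9}\rho^k$ for every $j$.

{\rm(d)} For every $j$ and every $f$ on $X$ with $\|f\|_2\le\lambda^{-10}$ there is a function $G$ on $\bS$ such that
$$
L_jW^k+G(D^2W^k)=\rho^kf\quad\text{on }X .
$$
Here $G$ is a supremum of linear forms, of norm at most $4\lambda^{-7}$, in the entries indexed by $\cE_j^k$.
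\end{lemma}

\begin{proof}
Let $\lambda\ge\mu\ge3$ and fix a sign. Define $r\in\bZ^K$ by $r_k=\pm\lambda$ and $r_j=\mu$ for $j\ne k$, and put $E^\pm=e^{r\cdot t-\lambda}$. Then $\rho^k=E^++E^-$. We evaluate functions on $Y$ at $\omega=r\cdot y$. Since $r$ has integer components, this gives functions on $X$.

For $e\in\bigcup_j\cE_j^{k\pm}$, the function $E^\pm\Phi_eZ_{\beta(e)}$ is a sum of at most two terms
$$
\operatorname{Re}\big(e^{\varkappa\cdot z-\lambda}\,\Xi(w,p)\big).
$$
Here $\Xi$ does not depend on $\lambda$ or $\mu$, and $\varkappa-r$ is a coordinate vector multiplied by $0$, $1$, or $\sqrt2$. In particular $|\varkappa_n|\ge1$ for all $n$. In each such term replace $\Xi$ by
$$
\Xi-\nu\sum_n\frac{t_n}{2\varkappa_n}\Delta_{w^n}\Xi,
$$
and let $U^\pm$ be the sum of the resulting functions over all these edges $e$.

The operator $\partial_{t_j}^2+\partial_{y_j}^2$ annihilates $e^{\varkappa\cdot z}$ and $t_ne^{\varkappa\cdot z}$ for $n\neq j$, and it maps $t_je^{\varkappa\cdot z}$ to $2\varkappa_je^{\varkappa\cdot z}$. So the terms of order $\nu$ in $L_jU^\pm$ cancel. By \eqref{sep}, the terms coming from $e$ are annihilated by $D_{e'}$ for every edge $e'\ne e$. Hence
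\begin{equation}\label{U}
L_jU^\pm=\nu^2E^\pm C_j^\pm,\qquad (D_eU^\pm)_{e\in\cE_j^{k\pm}}=E^\pm\big(A_j^{k\pm}+\nu B_j^\pm\big),
\end{equation}
and $D_eU^\pm=0$ for all other edges. Here $B_j^\pm$ and $C_j^\pm$ are functions on $Y$ whose $C^2$-norms are bounded by a constant depending only on $K$.

Set
$$
W^\pm=U^\pm-\lambda^{-9}E^\pm v,\qquad W^k=W^++W^-.
$$
Since $v$ depends only on $t$,
$$
-L_jW^\pm=\lambda^{-9}r_j^2E^\pm v_j^\pm,\qquad
v_j^\pm=v+\frac{2\partial_{t_j}v}{r_j}+\frac{\partial_{t_j}^2v-\lambda^{-3}C_j^\pm}{r_j^2}.
$$
Thus $\|v_j^\pm-v\|_2\le N(K)/\mu$. Let $\delta_0\le1$ be a constant from Lemma \ref{ext} that serves all the pairs in Lemma \ref{position}. Fix $\mu$ so that $\|v_j^\pm-v\|_2\le\delta_0/2$. This gives (c), and (a) is immediate from the formulas.

The first statement of (b) is already proved. The second follows from \eqref{U} for large $\lambda$, because $|A_k^{k+}|\ge1$ and $\partial_{t_k}E^+=\lambda E^+$.

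Finally, for large $\lambda$ Lemma \ref{ext} applies to
$$
A'=A_j^{k\pm}+\nu B_j^\pm,\qquad v'=v_j^\pm+\lambda^9r_j^{-2}f,
$$
and gives functions $H^\pm$. For $M\in\bS$ put
$$
G(M)=\lambda^{-9}r_j^2\sum_\pm H^\pm\big((M_e)_{e\in\cE_j^{k\pm}}\big),
$$
noting that $r_j^2$ is the same for both signs. By \eqref{U} and homogeneity, $G(D^2W^k)=\sum_\pm(-L_jW^\pm+E^\pm f)$. This is (d).
\end{proof}

\section{Cells and the function $u$}\label{s4}

Fix $\eta\in(0,1/100]$ and put $b_n=1-n\eta$. Let $R\ge32$ be a large power of $1+\sqrt2$, and set
$$
\lambda=\lceil20K\ln R\rceil,\qquad \sigma=e^{-8\eta\lambda},\qquad \gamma=e^{-9\eta\lambda}.
$$
In this section the constants $N$ depend only on $K$ and $\eta$, and never on $R$. We denote the first argument of a function on $X$ by $\tau$, and write $\partial_j=\partial/\partial\tau_j$.

For each $k$ we need three cut-off functions $\chi^k_n(\tau)$, $n=1,2,3$. Each is a product over $j$ of smooth functions of $\tau_j$ with values in $[0,1]$ that do not depend on $R$. The $j$th factor equals $1$ for $|\tau_j|\le b'$ and $0$ for $|\tau_j|\ge b''$, where $(b',b'')$ is as follows.
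$$
\begin{array}{c|ccc}
 & j=k & j=k-1 & \text{other } j\\ \hline
\chi_1^k & (b_1,b_0) & (b_6,b_5) & (b_1,b_0)\\
\chi_2^k & (b_4,b_3) & (b_7,b_6) & (b_2,b_1)\\
\chi_3^k & (b_5,b_4) & (1/4,1/2) & (1/4,1/2)
\end{array}
$$
Let $\Pi_n^k$, $n=1,2,3$, be the corresponding box $\{|\tau_j|\le b''\text{ for all }j\}$, and let
$$
\Pi_4^k=\{|\tau_k|\le b_5,\ |\tau_j|\le1/4\text{ for }j\ne k\}.
$$
These four boxes decrease, and $\chi_n^k=1$ on $\Pi_{n+1}^k$.

A \emph{cell} $Q$ of generation $n\ge0$ has \emph{type} $k=n$ modulo $K$ and \emph{amplitude} $a_Q=(\gamma R^{-2})^n$. It also has a center $c\in\bR^K$, scales $\ell_j>0$, and a label $p\in[0,1]$. Its local coordinates are
$$
\tau_j=(t_j-c_j)/\ell_j,\qquad y_j/\ell_j,\qquad w^j/\ell_j .
$$
Its \emph{state} $\xi_Q(x)\in X$ consists of $\tau$, the label $p$, and the angles of the local $y$- and $w$-coordinates. We put $Q_n=\{x:\tau\in\Pi_n^k\}$ and identify $Q$ with the set $Q_1$.

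There is one cell of generation $0$, with $c=0$, $\ell_j=1$, and $p=0$. The \emph{children} of a cell of type $k$ correspond to the vectors $c'$ with $c'_k=0$ and
$$
c'_j\in4R^{-1}\bZ,\qquad |c_j'|\le1/8\qquad\text{for }j\ne k .
$$
Their number $I$ satisfies $(R/32)^{K-1}\le I<R^{K-1}$. Number them once and for all. The $i$th child is defined by
\begin{equation}\label{child}
\begin{gathered}
\tau_k'=\tau_k,\quad \ell'_k=\ell_k,\qquad
\tau_j'=R(\tau_j-c'_j),\quad \ell_j'=\ell_j/R\quad(j\ne k),\\
p'=(2i-1+p)/(2I).
\end{gathered}
\end{equation}
A child has type $k+1$, so $|\tau_k|\le b_5$ on it. Hence the children of $Q$ are disjoint and lie in $Q_4$. After $K$ generations all the scales are multiplied by $R^{-(K-1)}$. In particular, the ratios of the scales of a cell depend only on its type.

The next lemma is the reason for using labels and two angles per coordinate.

\begin{lemma}\label{state}
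{\rm(i)} On the $i$th child $Q'$ of a cell $Q$ of type $k$, the state $\xi_{Q'}$ is an affine function of $\xi_Q$. This function depends only on $k$ and $i$, and its derivatives are bounded by $NR$.

{\rm(ii)} Let $f$ be smooth on $X$ and defined for all real $p$. Then there is a smooth function $f^\flat$ on $X$ such that $f(\xi_Q)=f^\flat(\xi_{Q'})$ on every child $Q'$ of every cell $Q$ of type $k$. The derivatives of $f^\flat$ of order at most $3$ at a point are bounded by $NR^{3K}$ times the supremum of those of $f$ over points with the same $\tau_k$.
\end{lemma}

\begin{proof}
Write $R=R_1+R_2\sqrt2$, where $R_1,R_2\in[0,R]$ are integers and $R_1^2-2R_2^2=\pm1$. Multiplying a coordinate $s$ by $R$ acts on its angles $(s,\sqrt2s)$ by the matrix with rows $(R_1,R_2)$ and $(2R_2,R_1)$. This is an automorphism of $\bT^2$, and its entries and those of its inverse are at most $2R$ in absolute value. Together with \eqref{child}, this proves (i).

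For (ii), take $\varsigma\in C_0^\infty(-1/2,3/2)$ equal to $1$ on $[0,1]$. Given $\xi'\in X$, let $\xi_i=(\tau_i,p_i,\theta_i)$ be its preimage under the $i$th map in (i). Thus $p_i=2Ip'-2i+1$. Put
$$
f^\flat(\xi')=\sum_i\varsigma(p_i)f(\xi_i).
$$
The summands have disjoint supports, and the maps $\xi'\mapsto\xi_i$ preserve $\tau_k$ and have derivatives bounded by $NR^{K}$.
\end{proof}

We apply (ii) to $W^{k-1}$ and cells of type $k-1$, and set
$$
V^k=\gamma^{-1}R^2\,(W^{k-1})^\flat .
$$
This is the building block of the parent, expressed in the units of a cell of type $k$. On $\Pi_3^k$ we have $|\tau_{k-1}|\le1/2$, so the values of $\rho^{k-1}$ involved are at most $Ne^{-\lambda/2}$. Also $R^{3K+2}\le e^{\lambda/4}$ and $25\eta\le1/4$. By Lemma \ref{block}(a), it follows that
\begin{equation}\label{V}
|D^nV^k|\le N\lambda^3e^{-16\eta\lambda}\quad\text{on }\{\tau\in\Pi_3^k\},\quad n\le3 ,
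\end{equation}
where $D^n$ stands for derivatives on $X$.

Next we define a convex function with a flat piece over each child. Fix an even $\psi_0\in C_0^\infty(-2,2)$ such that $\psi_0''\ge-2$ everywhere, $\psi_0''(s)=-2$ for $|s|\le b_3$, and $\psi_0''(s)\ge-1$ for $|s|\ge b_2$. Such a function exists because any even function in $C_0^\infty(-2,2)$ with zero integral is the second derivative of another one. Put
$$
\psi(s)=s^2+R^{-2}\sum_{c'}\psi_0\big(R(s-c')\big),\qquad
P^k(\tau)=\sigma\sum_{j\ne k}\psi(\tau_j),
$$
where $c'$ runs through the points of $4R^{-1}\bZ$ in $[-1/8,1/8]$. Then $\psi''\ge0$, the $C^2$-norm of $\psi$ on $[-1,1]$ is at most $N$, and $\psi(s)=s^2$ for $|s|\ge1/4$. On a child, for $j\ne k$,
\begin{equation}\label{flat}
\psi''(\tau_j)=0\ \text{ if }|\tau_j'|\le b_3,\qquad
\psi''(\tau_j)\ge1\ \text{ if }b_2\le|\tau_j'|\le1 .
\end{equation}

We can now define
\begin{equation}\label{u}
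u=\sum_Qa_Q\big(\kappa_QW^k(\xi_Q)-\chi_2^k(\tau)P^k(\tau)\big),\qquad
\kappa_Q=\chi_1^k(\tau)-\sum_{Q'}\chi_3^{k+1}(\tau').
\end{equation}
Here and below $k$, $\tau$, and $\ell_j$ refer to $Q$, and $Q'$ runs through the children of $Q$. We drop the superscript $k$ when the type is clear. From the definitions and \eqref{flat} we obtain two properties.

\smallskip
(P1) We have $0\le\kappa_Q\le1$, and $\kappa_Q=1$ on $Q_2\setminus\bigcup Q_3'$.

(P2) On each grandchild of $Q$ we have $\kappa_Q=0$, and the term of $Q$ in \eqref{u} is an affine function.
\smallskip

For (P2), note that a grandchild lies in some $Q'_4$, where $\chi_3^{k+1}=1$ and all $|\tau_j'|\le b_5$. By (P2), at any point $\kappa_Q\ne0$ for at most two cells, and these have different types.

The terms of one generation in \eqref{u} are smooth and have disjoint supports. The quantities $a_Q\ell_j^{-2}$ are multiplied by $\gamma^KR^{-2}<1$ every $K$ generations. Hence the series converges in $C^2(\bR^d)$. Let $\Sigma$ be the closed set of points that lie in cells of all generations. Then $u$ is smooth outside $\Sigma$, and $D^2u=0$ on $\Sigma$ by (P2).

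From now on we work in the interior $\Omega$ of a fixed cell of generation $2$. Write
$$
[\chi,f]_j=2\partial_j\chi\,\partial_jf+f\,\partial_j^2\chi .
$$
The following lemma collects the errors produced by the cut-offs. In each cell, the errors in block $k$ are cancelled by a small multiple of $\rho^k$. The errors in the other blocks are dominated by the convexity of $P^k$.

\begin{lemma}\label{errors}
If $R$ is large enough, there are smooth functions $f^k$ on $X$ with $\|f^k\|_2\le\frac12\lambda^{-10}$ such that the functions
\begin{equation}\label{R}
\cR_j=\sum_Q\frac{a_Q}{\ell_j^2}\Big([\kappa_Q,W]_j-\partial_j^2(\chi_2P)+\delta_{jk}\kappa_Q\rho^kf^k\Big)(\xi_Q)
\end{equation}
satisfy $\cR_j\le0$ in $\Omega$. Moreover, if $Q$ has type $k$, then $\cR_k=0$ in $\Omega\cap Q_2\setminus\bigcup Q_2'$.
\end{lemma}

\begin{proof}
For a cell of type $k$ define functions on $X$ by
\begin{align*}
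O_k&=[\chi_1,W]_k, & T_k&=-[\chi_2,P]_k-[\chi_3,V]_k,\\
O_j&=[\chi_1,W]_j-[\chi_2,P]_j, & T_j&=-\sigma\chi_2\psi''(\tau_j)-[\chi_3,V]_j\quad(j\ne k).
\end{align*}
In \eqref{R}, we charge the part of $[\kappa_Q,W]_j$ that comes from $\chi_3^{k+1}(\tau')$ to the child $Q'$. The first two terms in \eqref{R} then become $O_j+T_j$.

Next we charge $O_j$ to the parent. For a cell of type $k$ put
$$
\hat O_k=\gamma R^{-2}\sum_{Q'}O_k(\xi_{Q'}),\qquad
\hat O_j=\gamma\sum_{Q'}O_j(\xi_{Q'})\quad(j\ne k),
$$
where the $O_j$ are those of type $k+1$. By Lemma \ref{state}(i), these are smooth functions of $\xi_Q$ that depend only on $k$. The cell of generation $0$ has no parent, but its $O_j$ and $[\chi_3,V]_j$ vanish in $\Omega$. Therefore, in $\Omega$,
\begin{equation}\label{R2}
\cR_j=\sum_Q\frac{a_Q}{\ell_j^2}\big(T_j+\hat O_j+\delta_{jk}\kappa_Q\rho^kf^k\big)(\xi_Q).
\end{equation}

\emph{The case $j=k$.} Define
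$$
f^k=-(T_k+\hat O_k)/\rho^k .
$$
By the table, $T_k$ and $\hat O_k$ vanish unless $\tau\in\Pi_2^k$ and $|\tau_k|\ge b_7$. On this set $\kappa_Q=1$ by (P1), since $|\tau_k|\le1/2$ on every $Q_3'$. So cells of type $j$ contribute nothing to \eqref{R2}.

To estimate $f^k$, recall that $P^k$ does not depend on $\tau_k$. Together with \eqref{V}, this gives $\|T_k\|_2\le N\lambda^3\sigma$. For a child we have $\|O_k\|_2\le N\lambda^3$. Here we use Lemma \ref{block}(a) and the fact that $\partial_kP^{k+1}=2\sigma\tau_k$ on the support of $\partial_k\chi_2^{k+1}$. The children are disjoint, and by Lemma \ref{state}(i) two derivatives cost a factor $NR^2$. Hence $\|\hat O_k\|_2\le N\lambda^3\gamma$.

For $|\tau_k|\ge b_7$, the derivatives of $1/\rho^k$ of order at most two are bounded by $N\lambda^2e^{7\eta\lambda}$. Thus
$$
\|f^k\|_2\le N\lambda^5e^{-\eta\lambda}\le\tfrac12\lambda^{-10}
$$
for large $R$.

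\emph{The case $j\ne k$.} The term $[\chi_3,V]_j$ vanishes unless $\chi_2=1$ and $|\tau_j|\ge1/4$. There $\psi''(\tau_j)=2$, while $|[\chi_3,V]_j|\le\sigma$ for large $R$ by \eqref{V}.

The term $\hat O_j$ vanishes except on the parts of the children where $b_2\le|\tau_j'|\le1$. There $\chi_2=1$ and $[\chi_3,V]_j=0$, and $\psi''(\tau_j)\ge1$ by \eqref{flat}. Also $|\hat O_j|\le N\lambda\gamma\le\sigma$ for large $R$.

Hence $T_j+\hat O_j\le0$, and so $\cR_j\le0$. We also see that $T_j+\hat O_j$ vanishes outside $Q_2$, and on the parts of the children where $|\tau_j'|\le b_3$.

\emph{Equality.} Let $Q$ have type $k$ and let $x\in\Omega\cap Q_2\setminus\bigcup Q_2'$. Consider a cell $\tilde Q$ of type different from $k$. If $\tilde Q$ is not an ancestor of $Q$, then $x\notin\tilde Q_2$. If it is, then $x$ lies in a child $\tilde Q'$ and satisfies $|\tau'_k|\le b_3$ there. Indeed, either $\tilde Q'=Q$ and $x\in Q_2$, or $x\in\tilde Q_4'$. In all cases the term of $\tilde Q$ in $\cR_k(x)$ vanishes. Hence $\cR_k(x)=0$.
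\end{proof}

\section{The equation and the main result}\label{s5}

We keep the notation of Section \ref{s4} and assume that $R$ is large.

\begin{lemma}\label{equation}
There is a Bellman operator $F$ such that $F[u]=0$ in $\Omega$.
\end{lemma}

\begin{proof}
The operator $L=\sum_jL_j$ is uniformly elliptic. By \eqref{u} and \eqref{R}, in $\Omega$ we have
\begin{equation}\label{Lu}
L_ju=\cR_j+\sum_Q\frac{a_Q}{\ell_j^2}\,\kappa_Q\big(L_jW^k-\delta_{jk}\rho^kf^k\big)(\xi_Q).
\end{equation}
Lemmas \ref{block}(c) and \ref{errors} show that $L_ju\le0$. Hence $Lu\le0$ in $\Omega$.

Suppose $\kappa_Q>0$ at a point of $\Omega$. By (P2), near this point $u$ differs by an affine function from the sum of the terms in \eqref{u} that belong to $Q$, its parent, and its children. On $Q$, the term of the parent equals
$$
a_Q\big((1-\chi_3^k)V^k-\gamma^{-1}R^2(P^{k-1})^\flat\big)(\xi_Q).
$$
So by Lemma \ref{state} this sum is $a_Q$ times a smooth function of $\xi_Q$ that depends only on $k$. The ratios of the scales also depend only on $k$. Consequently there are smooth functions $\Gamma^k$ on $X$ such that
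\begin{equation}\label{Gamma}
Lu=a_Q\ell_k^{-2}\,\Gamma^k(\xi_Q)\quad\text{in }\Omega\cap\{\kappa_Q>0\}.
\end{equation}

Since $\rho^k>0$ on $X$, we can choose $\varepsilon_1\in(0,1)$, depending on $R$, so that $\|\varepsilon_1\Gamma^k/\rho^k\|_2\le\frac12\lambda^{-10}$ for all $k$. Let $G_j^k$ be given by Lemma \ref{block}(d) with
$$
f=\delta_{jk}\big(f^k-\varepsilon_1\Gamma^k/\rho^k\big).
$$
Define
$$
F_j[u]=L_ju+\varepsilon_1Lu+\sum_kG_j^k(D^2u),\qquad F=\max_jF_j .
$$
The sum over $k$ is a supremum of linear forms in $D^2_{w^j}u$ of norm at most $4K\lambda^{-7}\le\nu$. The operator $L_j$ contains $\nu\Delta_{w^j}$. Hence $F$ is a supremum of linear operators whose coefficient matrices have spectrum in $[\varepsilon_1\nu,3]$. Passing to the closure of this set of matrices, we see that $F$ has the form \eqref{bellman}.

The cut-off functions and the $P^k$ depend only on $t$. By Lemma \ref{block}(b), it follows that
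\begin{equation}\label{entries}
D_eu=\sum_{Q\text{ of type }k}\frac{a_Q}{\ell_j^2}\,\kappa_Q\,(D_eW^k)(\xi_Q),\qquad e\in\cE_j^k .
\end{equation}
At each point at most one term of this sum is present. Since $G_j^k$ is positively homogeneous, $G_j^k(D^2u)$ is given by the same sum with $G_j^k(D^2W^k)$ in place of $D_eW^k$. Combining this with \eqref{Lu}, \eqref{Gamma}, and Lemma \ref{block}(d), we obtain in $\Omega$
$$
F_j[u]=\cR_j+\varepsilon_1\Big(1-\sum_{Q\text{ of type }j}\kappa_Q\Big)Lu\le0 .
$$

If $x\in\Omega\setminus\Sigma$, let $Q$ be the cell of highest generation such that $x\in Q_2$, and let $k$ be its type. Then $\kappa_Q(x)=1$ by (P1) and $\cR_k(x)=0$ by Lemma \ref{errors}. Thus $F_k[u](x)=0$. If $x\in\Sigma$, then $D^2u(x)=0$. In both cases $F[u](x)=0$.
\end{proof}

\begin{theorem}\label{main}
Take an integer $K\ge4$, $d\ge K(3600K^2+2)$, $\alpha\in(2/(K-1),1)$, and $\varepsilon\in(0,1)$. Then there exist a Bellman operator $F$ on $\bR^d$, a function $u\in C^2(\bar B_1)$ with $F[u]=0$ in $B_1$, and a closed set $\Sigma\ni0$ of measure zero with the following properties.

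The function $u$ is infinitely differentiable in $B_1\setminus\Sigma$, and the Hausdorff dimension of $\Sigma\cap B_1$ is at least $d-\varepsilon$. For every $x_0\in\Sigma\cap B_1$ and every ball $B\subset B_1$ centered at $x_0$,
\begin{gather}
\limsup_{x\to x_0}\frac{|D^2u(x)-D^2u(x_0)|}{|x-x_0|^\alpha}=\infty,\label{m1}\\
D^2u\notin W^\alpha_1(B),\label{m2}\\
\int_{B\setminus\Sigma}|D^3u|^\varepsilon\,dx=\infty.\label{m3}
\end{gather}
\end{theorem}

\begin{proof}
We may assume $d=K(3600K^2+2)$. In higher dimensions we extend $u$ as a constant in the additional variables and add their Laplacian to $F$. We take $u$, $\Sigma$, and $F$ constructed above, and prove the assertions in $\Omega$. A translation and a dilation then give the theorem, since $F$ is homogeneous.

Define $\alpha_0$ and $\varepsilon_0$ by
$$
\gamma^KR^{-2}=R^{-(K-1)\alpha_0},\qquad I^K=R^{(K-1)(K-\varepsilon_0)}.
$$
Then $0<\varepsilon_0\le K\ln32/\ln R$, and as $R\to\infty$,
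$$
\alpha_0\to\frac{2+180K^2\eta}{K-1}.
$$
We first choose $\eta$ small and then $R$ large, so that the preceding lemmas apply and
\begin{equation}\label{choice}
\alpha_0+\varepsilon_0<\alpha,\qquad \varepsilon_0<\varepsilon(1-\alpha_0).
\end{equation}
From here on, the constants $c>0$ may depend on $R$ and $B$, but not on the generation.

A cell $Q$ of generation $Kn$ has type $0$. All its scales equal $\ell=R^{-(K-1)n}$, and $a_Q\ell^{-2}=\ell^{\alpha_0}$. Its projection to the $t$-variables is a similar copy of $\Pi_1^0$. This copy contains $I^K$ disjoint copies from generation $K(n+1)$, always arranged in the same way.

Hence $\Sigma=\Sigma_0\times\bR^{d-K}$, where $\Sigma_0$ is a self-similar set with disjoint pieces. Its Hausdorff dimension is the similarity dimension $K-\varepsilon_0$ (see \cite[Chapter 9]{Fa}). It follows that $\Sigma$ has measure zero and has dimension at least $d-\varepsilon_0\ge d-\varepsilon$ near each of its points.

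Let $Q$ be a cell of generation $Kn$ with $n\ge1$, and put
$$
Q^*=\{x:\ b_3\le\tau_0\le b_2,\ |\tau_j|\le1/4\text{ for }j\ne0\},\qquad
\cD u=(D_eu)_{e\in\cE_0^{0+}}.
$$
The set $Q^*$ does not meet the children of $Q$, and $\kappa_Q=1$ on it. By \eqref{entries} and Lemma \ref{block}(b),
\begin{equation}\label{lower}
|\cD u|\ge c\,\ell^{\alpha_0},\qquad |\partial_{t_0}\cD u|\ge c\,\ell^{\alpha_0-1}\qquad\text{on }Q^* .
\end{equation}
If $x_0\in\Sigma\cap Q$, then $D^2u(x_0)=0$, and $Q^*$ contains a point within distance $2\sqrt K\,\ell$ of $x_0$. Since $\alpha_0<\alpha$, this proves \eqref{m1}.

Let $B'$ be the ball concentric with $B$ and of half its radius. It contains the product of the $t$-projection of some cell with a cube in the remaining variables. Therefore, for all large $n$, the union $U_n$ of the sets $Q^*\cap B'$ over cells of generation $Kn$ satisfies
$$
|U_n|\ge c\,I^{Kn}\ell^K=c\,\ell^{\varepsilon_0}.
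$$
By \eqref{lower}, the integral in \eqref{m3} is at least $c\,\ell^{\varepsilon_0-\varepsilon(1-\alpha_0)}$. By \eqref{choice} this tends to infinity as $n\to\infty$, which proves \eqref{m3}.

Finally, let $h$ be the vector of length $\ell/2$ in the positive $t_0$-direction, and let $x\in Q^*$. At $x+h$ we have $1<\tau_0<2$. So $x+h$ lies in the parent of $Q$ but in none of its children. By (P2), $\kappa$ vanishes at $x+h$ for every cell of type $0$. Then \eqref{entries} gives $\cD u(x+h)=0$, and hence
$$
\int_{B'}|D^2u(x+h)-D^2u(x)|\,dx\ge c\,|h|^{\alpha_0+\varepsilon_0}.
$$
If $D^2u$ were in $W^\alpha_1(B)$, the left-hand side would be $O(|h|^\alpha)$ as $h\to0$. This contradicts \eqref{choice} and proves \eqref{m2}.
\end{proof}

The case $K=4$ gives the following.

\begin{corollary}\label{cor1}
If $d\ge230408$, there are a Bellman operator $F$ and a solution $u\in C^2(\bar B_1)$ of $F[u]=0$ such that $D^2u$ is not of bounded variation in any neighborhood of the origin. In particular $u\notin W^3_1(B_{1/2})$. The distributional third derivatives of $u$ in $B_{1/2}$ belong to no space $L_p(w\,dx)$ with $1<p<\infty$ and $w\in A_p$, and to no mixed-norm space $L_{p_1,\dots,p_d}$ with all $p_i\ge1$.
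\end{corollary}

Indeed, functions of bounded variation in a ball belong to $W_1^\alpha$, and on a ball all the spaces listed are contained in $L_1$ by H\"older's inequality.

The corresponding a priori estimates fail as well, even for smooth operators and for finite families.

\begin{corollary}\label{cor2}
Let $d$ and $\alpha$ be as in Theorem \ref{main}. There are $\delta>0$, smooth convex functions $F_n$ with $F_n(0)=0$ and $DF_n\in\bS_\delta$, and uniformly bounded classical solutions $u_n$ of $F_n[u_n]=0$ in $B_1$ such that
$$
\|D^2u_n\|_{W^\alpha_1(B_{1/2})}\to\infty .
$$
The same is true with Bellman operators $F_n$ given by finite subsets of $\bS_\delta$.
\end{corollary}

\begin{proof}
Take $F$ and $u$ from Theorem \ref{main}. In the first case mollify $F$ and subtract the value at zero. In the second case replace $\cA$ by a finite $1/n$-net in it. In both cases $F_n[u]\to0$ uniformly in $B_1$.

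Let $u_n\in C^2(B_1)\cap C(\bar B_1)$ solve $F_n[u_n]=0$ with $u_n=u$ on $\partial B_1$; such solutions exist for convex uniformly elliptic operators (see \cite[Chapter 9]{CC}). By the maximum principle $u_n\to u$ uniformly. By the Evans--Krylov estimate, the $D^2u_n$ are equicontinuous in $B_{1/2}$, so they converge there to $D^2u$. It remains to use \eqref{m2} and Fatou's lemma.
\end{proof}

\begin{remark}
The function $u$ is also a stationary solution of $\partial_tu+F[u]=0$. So the same conclusions hold for parabolic Bellman equations.
\end{remark}

\begin{remark}
In Theorem \ref{main} one can take $\alpha$ of order $d^{-1/3}$. We do not know whether, in a fixed dimension, the Hessians of all solutions lie in $W^\alpha_1$ for some $\alpha=\alpha(d)>0$ independent of $\delta$.
\end{remark}

\end{document}
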